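\documentclass[reqno]{amsart}
\usepackage[centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\n}{\mathbf n}
\newcommand{\FF}{\mathfrak F}
\newcommand{\ca}{\mathcal}
\newcommand{\Kb}{\overline K}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{On the irreducibility of covers of abelian varieties above torsion points}
\author{Claude}
\date{Autonomous unpublished manuscript}

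\begin{abstract}
Let $A$ be a geometrically simple abelian variety over a number field $K$ that does not have potentially good reduction everywhere, and let $K(T)$ be the field generated by its torsion points. We show that a cover of $A$ satisfying the pull-back condition has an irreducible fibre over $K(T)$ above all but finitely many torsion points. This proves Zannier's conjecture on torsion points and ramified covers for such $A$, in every dimension.
\end{abstract}

\maketitle

\section{Introduction and main result}

Hilbert's Irreducibility Theorem says that a cover of affine space over a number field has irreducible fibres above most rational points. For other commutative algebraic groups $G$, isogenies give counterexamples, and Zannier \cite{Zan} isolated the condition that excludes them. By a \emph{cover} we mean a finite surjective morphism $\pi\colon Y\to G$ with $Y$ normal and geometrically integral. The pull-back condition is:
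\begin{itemize}
\item[(PB)] The pull-back of $Y$ by $[m]\colon G\to G$ is geometrically irreducible for every $m\geq1$.
\end{itemize}

Two kinds of specializations have been studied under (PB). The first kind are the points of a finitely generated group. For tori, Zannier \cite{Zan} found irreducible fibres above a whole coset of finite index. Bary-Soroker, Garzoni and Matei \cite{BGM} showed, under the Generalized Riemann Hypothesis, that $f(a_1^{n_1},\dots,a_r^{n_r},X)$ is irreducible for almost all exponents. The coset theorem for abelian varieties is due to Corvaja, Demeio, Javanpeykar, Lombardo and Zannier \cite{CDJLZ}.

The second kind are the torsion points. Dvornicich and Zannier \cite{DZ} proved that a (PB) cover of $\Gm^r$ has irreducible fibres over the field of all roots of unity above every torsion point outside a proper closed subset; see \cite[Theorem~2.1]{Zan}. The coset theorem for tori is derived from this result. Zannier observed that its proof does not carry over to abelian varieties, and proposed the following \cite[\S2]{Zan}.

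\begin{conjecture}[Zannier]
Let $A$ be an abelian variety over a number field $K$, let $T$ be its group of torsion points, and let $\pi\colon Y\to A$ be a cover. If $\pi(Y(K(T)))\cap T$ is Zariski dense in $A$, then $\pi$ is an isogeny, for a suitable choice of origin on $Y$.
\end{conjecture}

Zannier allows dominant rational maps of finite degree, and this case reduces to ours by normalization. We prove the conjecture for simple abelian varieties that degenerate at some place.

\begin{theorem}\label{t:main}
Let $A$ be a geometrically simple abelian variety over a number field $K$. Assume that there is a finite place at which $A$ does not have potentially good reduction. Then Zannier's conjecture holds for $A$. Moreover, if a cover $\pi\colon Y\to A$ satisfies \emph{(PB)}, then $\pi^{-1}(\zeta)$ is irreducible over $K(T)$ for all but finitely many $\zeta\in T$.
\end{theorem}

Nothing is assumed about the dimension of $A$, its endomorphisms, the image of its Galois representations, or the degree and reduction of the cover. Condition (PB) cannot be dropped, since every torsion fibre of $[2]\colon A\to A$ splits over $K(T)$.

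For elliptic curves, the hypothesis on $A$ says that the $j$-invariant is not integral. In higher dimension, let $h\in\Z[x]$ be monic of degree $n\geq5$ with Galois group $S_n$, and suppose that some odd prime divides its discriminant exactly once. The Jacobian of $y^2=h(x)$ is geometrically simple by \cite{Zar}, and it has toric rank one at that prime. So the theorem applies to it. Almost all $h$ of a given degree have these properties; $x^5-x-1$ is an example.

The closest earlier work known to us is that of Bary-Soroker, Fehm and Petersen \cite{BFP}. As a step towards the conjecture, they prove the weak Hilbert property over $\Q(T)$ for elliptic curves defined over $\Q$. This produces points with irreducible fibres, but it does not describe the fibres above torsion points. Vojta's conjecture, of which a proof has recently been announced \cite{OAI}, concerns points of bounded degree, whereas the degrees of torsion points tend to infinity. We do not use it.

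We do not treat non-simple abelian varieties, or those with potentially good reduction everywhere. The proof gives no bound for the exceptional torsion points.

\section{Method of Proof}

We work with the following statement about rational points.

\begin{theorem}\label{t:points}
Let $A$ be as in Theorem~\ref{t:main}, and let $\pi\colon Y\to A$ be a cover that is not \'etale. Then only finitely many points of $Y(K(T))$ lie above torsion points.
\end{theorem}

This contains the conjecture for $A$, because an \'etale cover of $A$ is geometrically an isogeny. To deduce the second part of Theorem~\ref{t:main}, enlarge $K$ so that the Galois closure $\widehat Y\to A$ is geometrically integral. By (R1) below, all but finitely many $\zeta\in T$ lie outside the branch locus. For such $\zeta$, let $G_\zeta$ be a decomposition group above $\zeta$ over $K(T)$. Then $\zeta$ lifts to a $K(T)$-point of $\widehat Y/G_\zeta$. If $\pi^{-1}(\zeta)$ is reducible over $K(T)$, then $Y\times_A(\widehat Y/G_\zeta)$ is reducible. An \'etale cover is geometrically dominated by some $[m]$, so (PB) shows that $\widehat Y/G_\zeta\to A$ is not \'etale. There are finitely many possibilities for $G_\zeta$, and Theorem~\ref{t:points} applies to each.

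We now outline the proof of Theorem~\ref{t:points}. Let $y\in Y(K(T))$ lie above a torsion point $\zeta$ of large order $N$, and put $D=[K(y):K]$. The homotheties in $\Gal(K(T)/K)$ are central. So if a homothety $h_m$ maps $\zeta$ to $m\zeta$, then $h_my$ lies above $m\zeta$ and is again defined over $K(y)$. The point $(y,h_{m_1}y,\dots,h_{m_s}y)$ therefore has only $D$ conjugates, however large $s$ is. Let $X$ be the set of these conjugates. We take $s\asymp\log N$ and $m_a\leq N^\varepsilon$, and obtain two incompatible conclusions.
\begin{enumerate}
\item Since $\pi$ is ramified, the covers $[m_a]^*Y$ are far from dependent on any curve of moderate genus. It follows that polynomials of degree $N^{\varepsilon}$ take arbitrary values on $X$ (Lemma~\ref{l:interp}).
\item At the bad place, inertia moves $\zeta$ along the torus in the Raynaud uniformization, in orbits whose length is a fixed power of $N$. Suppose that the cover splits on a polyannulus around $\zeta$ after a Kummer pull-back of bounded degree. Then each orbit in $X$ lies on one analytic polyannulus, where a polynomial of degree $N^\varepsilon$ has only $N^{O(\varepsilon)}$ Laurent coefficients of appreciable size. This makes the interpolation determinant too small for the product formula (Lemma~\ref{l:det}).
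\end{enumerate}
The splitting assumed in (2) can fail for a general point of $Y$, because the cover may be wild at the bad place. Proposition~\ref{p:regular} shows that it holds for most conjugates of a point defined over $K(T)$.

Several of the ideas have precedents. Homotheties were used for torsion points on subvarieties by Lang and Hindry \cite{Hin}. Step (1) follows the pattern of the zero estimates of Masser and W\"ustholz \cite{MW}. Step (2) is a $p$-adic determinant argument in the tradition of Bombieri--Pila \cite{BP} and Heath-Brown \cite{HB}. The use of equidistribution on the skeleton at a degenerate place is due to Gubler \cite{Gub}.

We quote the following global results. Here $A$ and $\pi$ are as in Theorem~\ref{t:points}, and $\ca L$ is a symmetric very ample line bundle on $A$.
\begin{itemize}
\item[(R1)] Let $\Theta\subsetneq A$ be closed. As $A$ is simple, $\Theta\cap T$ is finite (Raynaud \cite{Ray}), and $\#(\Theta\cap\Z x)$ is bounded independently of $x\in A(\Kb)$ (R\'emond \cite{Rem}).
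\item[(R2)] There is $c_0\geq1$ such that, for every $u\in\widehat\Z^\times$, some element of $\Gal(K(T)/K)$ acts on $T$ as $u^{c_0}$ (Serre; see \cite{Win}).
\item[(R3)] The $K$-isogeny class of $A$ is finite, and the Galois module $V_pA$ is semisimple with commutant $\End_K(A)\otimes\Q_p$ (Faltings \cite{Fal}).
\item[(R4)] There is $c_1>0$ such that $2g(Z)-2\geq c_1\deg\psi^*\pi^*\ca L$ for every nonconstant map $\psi$ from a smooth projective curve $Z$ to $Y_{\Kb}$. Indeed, $Y$ is Kobayashi hyperbolic \cite[Theorem~5.2]{NWY}, and the inequality follows by a theorem of Demailly \cite[Theorem~1.2]{JK}.
\item[(R5)] Let $V\subset\mathbb P^n$ be a union of $e$-dimensional irreducible components of an intersection of hypersurfaces of degree at most $\Delta$. Put $k_0=(n-e)(\Delta-1)$. For $k>k_0$, the Hilbert function of $V$ at $k$ is at least $\binom{k+e-k_0}{e}\deg V$ (Chardin--Philippon \cite[Corollaire~3]{CP}). In particular, if $e=0$, then $V$ imposes independent conditions in degree $n\Delta$. If $V$ is an irreducible curve, comparison with the Hilbert polynomial shows that its genus is at most $n\Delta\deg V$.
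\end{itemize}

\section*{Notation List}

\noindent\begin{tabular}{@{}lp{0.76\textwidth}}
$g$, $d$ & the dimension of $A$ and the degree of $\pi$.\\
$v$, $p$, $e_v$ & the bad place, its residue characteristic and its absolute ramification index. We fix $\Kb\subset\Kb_v\subset\mathbb C_p$ and also write $v$ for the valuation with $v(p)=1$.\\
$G_K$, $G_p$ & the absolute Galois group of $K$ and its image in $\mathrm{GL}(T_pA)$.\\
$H$, $H(n)$ & the image in $G_p$ of the inertia group at $v$, and $H\cap(1+p^n\End T_pA)$.\\
$G^u$ & the upper ramification groups of $\Gal(\Kb_v/K_v)$.\\
$K_v^{\rm nr}$, $K_v^{\rm t}$ & the maximal unramified and tame extensions of $K_v$.\\
$\ca U(\rho)$ & the polyannulus $\{z\in\Gm^r: |v(z_j)|\leq\rho\text{ for all }j\}$.\\
$z^{\n}$, $z^Q$ & $z_1^{n_1}\cdots z_r^{n_r}$ and $(z_1^Q,\dots,z_r^Q)$.\\
$C$ & a positive constant, which may change from line to line.
\end{tabular}

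\smallskip
Conjugates are always taken over $K$, unless another field is named.

\section{Preliminary lemmas}

Let $A$ and $\pi$ be as in Theorem~\ref{t:points}. Enlarging $K$ only strengthens that theorem. So we assume that all endomorphisms of $A$ and all points of $A[p]$ are defined over $K$, that the Zariski closure of $G_p$ is connected, and that $A$ has split semistable reduction at $v$, of toric rank $r\geq1$. Then $G_p$ is a pro-$p$ group, so $H$ is also the image of wild inertia.

Fix a nonempty affine open $A^\circ\subset A$ such that $Y^\circ=\pi^{-1}(A^\circ)$ has coordinate ring $\ca O(A^\circ)[\varphi]$, where $\varphi$ is a root of a monic polynomial $\Phi$ of degree $d$ with invertible discriminant. We embed $Y^\circ$ in an affine space, using as \emph{coordinates} $\varphi$ and a set of generators of $\ca O(A^\circ)$. The complement $\Theta=A\smallsetminus A^\circ$ is an ample divisor. By (R1), all torsion points of large order lie in $A^\circ$.

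We recall the uniformization of $A$ at $v$ \cite{BL}. There are an extension $1\to\Gm^r\to E\to B\to0$ of an abelian scheme $B$ over $\ca O_v$, a lattice $\Lambda\subset E(K_v)$, and an isomorphism $A^{\rm an}=E^{\rm an}/\Lambda$ over $K_v$. Let $\iota\colon\Gm^{r,\rm an}\to A^{\rm an}$ be the induced map. Let $\val\colon E(\mathbb C_p)\to\R^r$ be the homomorphism that vanishes on integral points and is the coordinatewise valuation on $\Gm^r$. It identifies $\Lambda$ with a subgroup of finite index in $v(K_v^\times)^r$, and induces a continuous map $\trop\colon A^{\rm an}\to\R^r/\Lambda$. On torsion points there is an exact sequence
\[
0\to E_{\rm tor}\to T\xrightarrow{\trop}\Q\Lambda/\Lambda\to0,
\]
compatible with the action of $\End A$.

Fix a fundamental parallelepiped for $\Lambda$, and finitely many local sections $\mathfrak s$ of $E\to B$ whose domains cover $B$. The lift of $\zeta\in T$ with $\val$ in the parallelepiped can be written as
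\begin{equation}\label{e:bt}
\mathfrak s(b)\cdot t,\qquad b\in B(K_v(\zeta)),\quad t\in\Gm^r(K_v(\zeta)),
\end{equation}
with $\mathfrak s(b)$ integral. If $\tau\in\Gal(\Kb_v/K_v)$ satisfies $\tau\zeta=\zeta+\iota(\omega)$ with $\omega$ a torsion point of $\Gm^r$, then $\tau b=b$ and $\tau t=\omega t$. If the order $N$ of $\zeta$ is prime to $p$, then $b$ is defined over $K_v^{\rm nr}$, because $Nb\in B(K_v)$, and so is $t^N$. In particular, wild inertia acts trivially on the prime-to-$p$ torsion.

We quote two more results.
\begin{itemize}
\item[(R6)] For $\alpha\in\R^r$, let $\mathfrak x_\alpha$ be the image in the Berkovich space $A^{\rm an}_{\mathbb C_p}$ of the monomial point of $E^{\rm an}$ that lies over the Gauss point of $B$ and has $\val=\alpha$. It lies over the generic point of $A$. For torsion points whose orders tend to infinity, the uniform measures on their Galois orbits converge weakly to the image of the Haar measure of $\R^r/\Lambda$ under $\alpha\mapsto\mathfrak x_\alpha$ (Yuan \cite{Yua} and Gubler \cite{Gub}; the sequence is generic by (R1)).
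\item[(R7)] Let $H^u$ be the image of $G^u$ in $H$. There is $C$ such that $H^{e_vn+C}\subset H(n)\subset H^{e_vn-C}$ for all large $n$ (Sen \cite{Sen72}).
\end{itemize}

\begin{lemma}\label{l:nu}
There is $\nu\in\End(T_pA)$ with $\nu(T_pE)=0$ and $\nu(V_pA)=V_p\Gm^r$, such that $1+a\nu\in H$ for all $a\in\Z_p$.
\end{lemma}

\begin{proof}
The representation $V=V_pA$ of the inertia group is semistable. Through the comparison isomorphism, its monodromy operator gives a $B_{\rm st}$-linear endomorphism of $B_{\rm st}\otimes V$. By \cite{CI}, this endomorphism is induced by the monodromy pairing. So it kills $V_pE$ and has image $B_{\rm st}\otimes V_p\Gm^r$. By functoriality it preserves $B_{\rm st}\otimes V'$ for every $H$-stable subspace $V'$ of a tensor space of $V$. Hence it lies in $B_{\rm st}\otimes\Lie\ca H$, where $\ca H$ is the Zariski closure of $H$. Since $V$ is Hodge--Tate, $\Lie\ca H=\Lie H$ by \cite{Sen73}.

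Consider the $\Q_p$-space of elements of $\Lie H$ that kill $V_pE$ and take values in $V_p\Gm^r$. It contains an element of rank $r$ after extension of scalars, and so it contains one over $\Q_p$. The square of this element is zero, and we take for $\nu$ its multiple by a large power of $p$.
\end{proof}

Choose an element $\sigma'$ of the inertia group that generates the tame quotient and has order prime to $p$ in the profinite sense. It acts trivially on $T_pA$, and therefore fixes all roots of unity. Choose $\sigma''$ in wild inertia acting on $T_pA$ as $1+\nu$, and put $\sigma=\sigma'\sigma''$. Then $\sigma$ fixes all roots of unity, and there is a homomorphism $\omega\colon T\to(\Gm^r)_{\rm tor}$ with
\begin{equation}\label{e:sigma}
\sigma\zeta=\zeta+\iota(\omega(\zeta)),\qquad \ord\omega(\zeta)\gg\ord\trop\zeta .
\end{equation}
For the $p$-part of $\zeta$ this follows from Lemma~\ref{l:nu}. For the prime-to-$p$ part it holds because the order of $\sigma't/t$ is the order of $\val t$ modulo $v(K_v^\times)^r$.

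\begin{lemma}\label{l:order}
There is $c_2>0$ with the following property. If $\zeta\in T$ has large order $N$, then a proportion at least $c_2$ of its conjugates $\gamma\zeta$ satisfy $\ord\omega(\gamma\zeta)\geq N^{c_2}$.
\end{lemma}

\begin{proof}
Let $W$ be the group generated by the conjugates of $\zeta$. By (R3), $A/W$ belongs to a finite list. Composing $A\to A/W$ with one of finitely many isogenies, we get an isogeny $\psi\in\End A$ whose kernel contains $W$ with bounded index. Since $\psi$ is surjective on $E_{\rm tor}$, we have $\trop(\ker\psi)=\psi^{-1}\Lambda/\Lambda$. Both $\Q\Lambda$ and $H_1(A(\mathbb C),\Q)$ are free over the division algebra $\End A\otimes\Q$. So $\trop(\ker\psi)$ has order $(\deg\psi)^{r/2g}$, and
\[
\#\trop W\gg N^{r/2g}.
\]

For each prime $q$, choose $4g^2$ elements $\gamma_a\in G_K$ that span the image of $\Z_q[G_K]$ in $\End T_qA$. Let $\zeta_q$ and $W_q$ be the $q$-parts of $\zeta$ and $W$. For any $\gamma\in G_K$, the points $\gamma_a\gamma\zeta_q$ generate $W_q$. Thus
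\[
\sum_a\log\ord\trop(\gamma_a\gamma\zeta_q)\geq\log\#\trop W_q.
\]
Average over $\gamma$ and sum over $q$. We find that the mean of $\log\ord\trop(\gamma\zeta)$ is at least $\frac{r}{8g^3}\log N-O(1)$. As this quantity never exceeds $\log N$, the lemma follows from \eqref{e:sigma}.
\end{proof}

For $\n\in\Z^r$, write $\langle\n,\cdot\rangle\colon V_p\Gm^r\to\Q_p(1)$ for the map induced by the character $z^\n$.

\begin{lemma}\label{l:generic}
If $\n\in\Z^r$ and $\xi\in T_pA$ are nonzero, then $\langle\n,\nu\gamma\xi\rangle\neq0$ for almost all $\gamma\in G_p$ with respect to Haar measure.
\end{lemma}

\begin{proof}
Otherwise this analytic function of $\gamma$ vanishes on an open set. It then vanishes on $G_p$, whose Zariski closure is connected. By (R3), the span of $G_p\xi$ is $\psi V_pA$ for some nonzero $\psi\in\End A\otimes\Q_p$. Since $\psi$ commutes with $\nu$, we get $\langle\n,\psi V_p\Gm^r\rangle=0$. But $\psi\mapsto\n\circ\psi$ is injective on the division algebra $\End A\otimes\Q$, and it remains injective after extension of scalars.
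\end{proof}

\begin{lemma}\label{l:displace}
Let $F$ be a finite extension of $K_v^{\rm nr}$, let $u\geq1$, and let $I$ be the index in $G^{u-1}$ of the subgroup that fixes $F$ pointwise. Then $v(\tau x/x-1)\geq1/(e_vI)$ for all $\tau\in G^u$ and $x\in F^\times$.
\end{lemma}

\begin{proof}
Let $\widetilde F\supset F$ be a finite Galois extension of $K_v^{\rm nr}$ with group $\Gamma$, and put $\Gamma'=\Gal(\widetilde F/F)$. Let $\widetilde\varpi$ and $\varpi$ be uniformizers of $\widetilde F$ and $F$. Put $i(\gamma)=v(\gamma\widetilde\varpi-\widetilde\varpi)$ and $\Gamma_s=\{\gamma:i(\gamma)\geq s\}$. By the definition of the upper numbering, $\Gamma^u=\Gamma_s$, where
\[
e_v\int_0^s\#\Gamma_a\,da=u+1.
\]
Let $s'\geq v(\widetilde\varpi)$ correspond in the same way to $u-1$. For $a\geq s'$ we have $\#(\Gamma'\cap\Gamma_a)\geq\#\Gamma_a/I$.

The element $\tau\varpi-\varpi$ is divisible by $\prod_{\gamma\in\Gamma'}(\tau\gamma\widetilde\varpi-\widetilde\varpi)$. This is shown in the proof of \cite[Ch.~IV, Proposition~3]{Ser}, which does not use the normality of $\Gamma'$. Therefore
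\[
v(\tau\varpi-\varpi)\geq\sum_{\gamma\in\Gamma'}\min(s,i(\gamma))=\int_0^s\#(\Gamma'\cap\Gamma_a)\,da\geq v(\varpi)+\frac1{e_vI}.
\]
This is the claim for $x=\varpi$. It follows for units, which are polynomials in $\varpi$ over the integers of $K_v^{\rm nr}$, and hence for all $x$.
\end{proof}

\section{Splitting on polyannuli}

\begin{definition}
A point $y\in Y^\circ(\Kb)$ is \emph{$Q$-regular} if there is an analytic map $\Psi\colon\ca U(Q^{-2})\to Y^\circ$ over $\mathbb C_p$ whose coordinates have valuation at least $-Q$, and which satisfies
\[
\Psi(1)=y,\qquad\pi\Psi(z)=\pi(y)+\iota(z^Q).
\]
\end{definition}

\begin{proposition}\label{p:regular}
Let $y_i\in Y^\circ(K(T))$ lie above torsion points $\zeta_i$ whose orders tend to infinity, and let $\eta>0$. There is $Q$ such that, for infinitely many $i$, a proportion at least $1-\eta$ of the conjugates of $y_i$ are $Q$-regular.
\end{proposition}

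The proof occupies this section. Suppose that the proposition fails. After passing to a subsequence, a proportion at least $\eta$ of the conjugates of $y_i$ are not $i!$-regular. Write $\zeta_i=\zeta_i'+\zeta_i''$, where $\zeta'_i$ has order prime to $p$ and $\zeta_i''$ has order $p^{n_i}$. Passing to a further subsequence, we are in one of two cases.
\begin{itemize}
\item[I.] $n_i=n$ is constant.
\item[II.] $n_i\to\infty$, and $\zeta_i''=p^{-n_i}\xi_i$ in $V_pA/T_pA$, where $\xi_i\to\xi\neq0$ in $T_pA$.
\end{itemize}

\subsection{Choice of conjugates}
Let $\Lambda^\vee\subset\Q^r$ be the lattice dual to $\Lambda$. On prime-to-$p$ torsion, $p^{-j}$ denotes the inverse of multiplication by $p^j$. We claim that, after replacing the $y_i$ by conjugates and passing to a subsequence, $y_i$ is not $i!$-regular and the following hold.
\begin{itemize}
\item[(a)] $\zeta_i\to\mathfrak x_\alpha$, where $\alpha$ is interior to the parallelepiped and $1,\alpha_1,\dots,\alpha_r$ are linearly independent over $\Q$.
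\item[(b)] In Case I, the limits $\chi_j=\lim_i\trop(p^{-j}\zeta_i')$ exist for all $j\geq0$. There is no nonzero $\n\in\Lambda^\vee$ such that $\n\cdot\chi_j\to0$ in $\R/\Z$ as $j\to\infty$.
\item[(c)] In Case II, $\langle\n,\nu\xi\rangle\neq0$ for all nonzero $\n\in\Z^r$.
\end{itemize}

To see this, restrict the Haar measure of $G_K$ to the set of $\gamma$ for which $\gamma y_i$ is not $i!$-regular. Push it forward to the compact metrizable space $A^{\rm an}_{\mathbb C_p}\times G_p\times\prod_{j\geq0}\R^r/\Lambda$ by
\[
\gamma\mapsto\big(\gamma\zeta_i,\ \gamma,\ (\trop(p^{-j}\gamma\zeta_i'))_j\big).
\]
Let $\mu$ be a weak limit of these measures; its mass is at least $\eta$. Its first marginal is bounded by the measure in (R6), and its second by Haar measure. In Case I, the remaining marginals are bounded by Haar measure, again by (R6). So the points at which (a), (b) or (c) fails form a $\mu$-null set; for (c) we use Lemma~\ref{l:generic}. Any other point in the support of $\mu$ is the limit of a sequence of conjugates of the required kind.

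Write the lift of $\zeta_i$ as $\mathfrak s(b_i)t_i$, as in \eqref{e:bt}. We may assume that $\mathfrak s$ does not depend on $i$. By (a), $\val t_i\to\alpha$, and $b_i$ tends to the Gauss point of $B$.

\subsection{Passage to the limit}
Fix a nonprincipal ultrafilter on the indices. From now on, limits and the words ``almost all $i$'' refer to it. Let $\mathbf C$ be the ring of bounded sequences in $\Kb_v$, modulo the sequences that tend to $0$. It is a complete algebraically closed field with valuation $\lim v$. Let $\ca O$ be its valuation ring.

Our sequences define points $b^*$, $t^*$, $\zeta^*$, $y^*$ over $\mathbf C$. Since $\mathfrak x_\alpha$ lies over $A^\circ$, we have $y^*\in Y^\circ(\mathbf C)$. Let $M$ be the completion of the algebraic closure of $K_v(b^*)$ in $\mathbf C$. The field $K_v(b^*)$ carries the Gauss valuation, so the value group of $M$ is $\Q$.

Choose compatible roots $\theta_Q$ of $t^*$, with $\theta_Q^Q=t^*$, and let $\FF_Q$ be the closure of $M(\theta_Q)$. By (a), distinct monomials $a\theta_Q^{\n}$ with $a\in M^\times$ have distinct valuations whenever their exponents differ. So $\FF_Q$ consists of the convergent series $\sum a_\n\theta_Q^\n$, and the valuation of such a series is the least valuation of a term. The uniformization is given by convergent power series on bounded parts of $E$, so it commutes with the passage to $\mathbf C$. Hence $\zeta^*$ is the image of $\mathfrak s(b^*)t^*$, and it is defined over $\FF_1$. Thus $y^*$ is algebraic over $\FF=\bigcup_Q\FF_Q$.

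\begin{lemma}\label{l:notsplit}
The point $y^*$ is not defined over $\FF$.
\end{lemma}

\begin{proof}
Suppose that $\varphi(y^*)\in\FF_Q$. Represent $\theta=\theta_Q$ by a sequence $\theta_i$ with $\theta_i^Q=t_i$. Choose a Laurent polynomial $R$ over $M$ with $R(\theta)$ very close to $\varphi(y^*)$, and represent it by a sequence $R_i$. Put $\zeta_i(z)=\zeta_i+\iota(z^Q)$. Consider the following conditions on $z\in\Gm^r(\Kb_v)$: the point $\zeta_i(z)$ lies in $A^\circ$; its coordinates and $R_i(\theta_iz)$ have valuation at least $-C$; and
\[
v\big(\Phi'(\zeta_i(z),R_i(\theta_iz))\big)\leq C,\qquad v\big(\Phi(\zeta_i(z),R_i(\theta_iz))\big)\geq C'.
\]
For $z=1$ they hold in the limit, with strict inequalities. Here $C$ depends only on $y^*$, and $C'$ is as large as we wish if $R$ is chosen suitably.

Let $z_i$ be any sequence with $\lim\val z_i=0$, and let $z^*$ be its limit. By (a), $\theta\mapsto\theta z^*$ defines an isometric $M$-embedding $\FF_Q\to\mathbf C$. It maps $\zeta^*$ to the limit of $\zeta_i(z_i)$. So the conditions hold at $z_i$ for almost all $i$. It follows that there is $\rho>0$ such that, for almost all $i$, they hold throughout $\ca U(\rho)$. Otherwise we could choose violating points $z_i$ with $\lim\val z_i=0$.

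Newton's method now refines $R_i(\theta_iz)$ to an analytic root of $\Phi(\zeta_i(z),\cdot)$ on $\ca U(\rho)$. This root is bounded independently of $i$. It equals $\varphi(y_i)$ at $z=1$, because both are very close to $R_i(\theta_i)$. Substituting $z\mapsto z^{i!/Q}$, we see that $y_i$ is $i!$-regular for almost all $i$. This is a contradiction.
\end{proof}

\subsection{An Artin--Schreier equation}
Put $\wp(w)=w^p-w$. This map is additive modulo $\ca O$ on the elements of valuation at least $-1/p$.

\begin{lemma}\label{l:AS}
There are $Q$, an element $w\in\FF_Q(y^*)$, and monomials $x_l=a_l\theta_Q^{\n_l}$ for $1\leq l\leq l_0$, where $l_0\geq1$ and $a_l\in M$, such that
\begin{equation}\label{e:AS}
\wp(w)\equiv x_1+\dots+x_{l_0}\pmod{\ca O},\qquad-1/p<v(x_1)<\dots<v(x_{l_0})<0 .
\end{equation}
The exponents $\n_l\in\Z^r$ are nonzero, and no two of them differ by a factor in $p^\Z$.
\end{lemma}

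\begin{proof}
The field $\FF$ is henselian, with divisible value group and algebraically closed residue field. So its absolute Galois group is pro-$p$. By Lemma~\ref{l:notsplit}, $\FF(y^*)$ contains $f^{1/p}$ for some $f\in\FF^\times$ that is not a $p$-th power. Monomials are $p$-th powers in $\FF$, so we may assume that $f=1+f_0$ with $v(f_0)>0$.

Let $1+\lambda$ be a primitive $p$-th root of unity, and put $v_0=v(\lambda^p)=p/(p-1)$. Suppose that $v(f_0)<v_0$. Let $f_1$ be the sum of $p$-th roots of the finitely many terms of $f_0$ of valuation less than $v_0$. Then
\[
v\big(f/(1+f_1)^p-1\big)\geq1+v(f_0)/p=v_0-(v_0-v(f_0))/p.
\]
Repeating this step, we may assume that $f=1+\lambda^px$ with $v(x)>-1/p$.

Put $w=(f^{1/p}-1)/\lambda$. The polynomial $((1+\lambda W)^p-1)/\lambda^p$ is monic and congruent to $W^p-W$ modulo $\lambda$. Hence $v(w)\geq\min(0,v(x)/p)$ and $\wp(w)\equiv x\pmod{\ca O}$. Modulo $\ca O$, the element $x$ is a finite sum of monomials of negative valuation.

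By subtracting elements of $\FF$ from $w$, we can replace any of these monomials by its $p$-th root, and we can remove the constant term, since $M$ is algebraically closed. In this way we merge all terms whose exponents differ by factors in $p^\Z$, and we discard those that become integral. If no term were left, we would have $w\in\ca O$. Then $w$ would be at distance less than $1$ from $\FF$, as the residue field of $\FF$ is algebraically closed. But the other conjugates of $w$ over $\FF$ are at distance exactly $1$ from $w$. Krasner's lemma would give $w\in\FF$, which is false. So some term is left, and it remains to take $Q$ sufficiently divisible.
\end{proof}

Write $\theta=\theta_Q$, represented by $\theta_i$ with $\theta_i^Q=t_i$, and put $\beta=-v(x_1)>0$. We may alter $w$ and the $x_l$ by elements of $\ca O$. So we assume that the $a_l$ are algebraic over $K_v(b^*)$, and that $w$ is a polynomial in $\theta^{\pm1}$ and $\varphi(y^*)$ with coefficients algebraic over $K_v(b^*)$. Specializing minimal polynomials, we represent these finitely many constants by tuples $\mathbf a_i$ of bounded degree over $K_v(b_i)$. This gives sequences $w_i$ and $x_{l,i}$. Let $k_0$ be the factorial of a bound for the degree of $\mathbf a_i$. Then the $k_0$-th power of any automorphism fixing $K_v(b_i)$ fixes $\mathbf a_i$.

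We now use that $y_i$ is defined over $K(T)$. Wild inertia acts on $K(T)$ through $H$. The group $H(n_i)$ fixes $\zeta_i$, so the $d!$-th powers of its elements fix $y_i$. Since $H$ is a $p$-adic Lie group, these powers include all of $H(n_i+C)$, for some $C$ independent of $i$. Hence $w_i$ lies in
\[
L_i=K_v^{\rm t}\big(A[p^{n_i+C}],\theta_i,\mathbf a_i\big),
\]
which has bounded degree over $K_v^{\rm t}(A[p^{n_i+C}])$. We shall show that $L_i$ contains a good approximation to $x_{1,i}^{1/p^j}$ for large $j$, and that this is impossible.

\subsection{End of the proof}
We choose automorphisms $\tau_i$ and an integer $j\geq1$ as follows.

In Case I, let $\tau_i=(\sigma')^{k_0}$, and let $j$ be arbitrary.

In Case II, let $J$ be a large integer, and let $j=J\dim H$. By (R7), for large $i$ some element of $G^{u_i}$, where $u_i=e_v(n_i-J)-C$, acts on $T_pA$ as $1+p^{n_i-J}\nu$. Let $\tau_i$ be its $k_0$-th power. In this case, all constants $C$ below are independent of $J$.

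In both cases $\tau_i$ fixes $b_i$, $\mathbf a_i$ and all roots of unity, and $\tau_i\theta_i=\omega_i\theta_i$ for a torsion point $\omega_i$ of $\Gm^r$. Choose compatible roots $x_{l,i}^{1/p^k}$ for $1\leq k\leq j$. Then $\tau_i$ multiplies $x_{l,i}^{1/p^k}$ by a root of unity $\omega_{l,k}$, depending on $i$, whose $p^k$-th power is $\omega_i^{\n_l}$. In Case I these roots of unity have order prime to $p$, and in Case II they have bounded order. So for large $i$ they lie in $L_i$, and $\tau_i$ preserves $L_i$.

Put
\[
\Pi=\prod_{(l,k)\neq(1,j)}(\omega_{1,j}-\omega_{l,k}).
\]
We have $(\omega_{1,j}/\omega_{l,k})^{p^j}=\omega_i^{\n_1-p^{j-k}\n_l}$, and the exponent is nonzero by Lemma~\ref{l:AS}.

In Case I, we have $\omega_i^\n\neq1$ for each fixed $\n\neq0$ and large $i$. Indeed, $\tau_i$ can fix $\theta_i^\n$ only if $k_0v(\theta_i^\n)\in v(K_v^\times)[1/p]$. But the power of $p$ in the denominator of $v(\theta_i^\n)$ is bounded, and $v(\theta_i^\n)$ tends to an irrational number. So $\Pi$ is a unit.

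In Case II, $\omega_i^Q$ is the image of $k_0p^{-J}\nu\xi_i$ in $V_p\Gm^r/T_p\Gm^r$. Let $\n$ range over $\n_1$ and the vectors $\n_1-p^k\n_l$ with $k\geq0$ and $(l,k)\neq(1,0)$. By (c), the values $\langle\n,\nu\xi\rangle$ are nonzero. They have bounded valuation, since they tend to $\langle\n_1,\nu\xi\rangle$ as $k\to\infty$. So for large $i$ the order of each $\omega_i^\n$ is divisible by $p^{J-C}$. It follows that $\omega_{1,j}$ and the ratios $\omega_{1,j}/\omega_{l,k}$ have order divisible by $p^{J+j-C}$. Therefore
\begin{equation}\label{e:omega}
v(\omega_{1,j}-1)\leq Cp^{-J-j},\qquad v(\Pi)\leq Cjp^{-J-j}.
\end{equation}
Thus $v(\Pi)\leq\beta/(4p^j)$ in both cases, provided that $J$ is large.

The $\tau_i$ define an isometric automorphism $\tau$ of $\mathbf C$. Put
\[
\widetilde w=w-\sum_{l=1}^{l_0}\sum_{k=1}^jx_l^{1/p^k}.
\]
By \eqref{e:AS}, $\wp(\widetilde w)\equiv\sum_lx_l^{1/p^j}\pmod{\ca O}$, so $v(\widetilde w)=-\beta/p^{j+1}$. Apply the operator $\prod_{(l,k)\neq(1,j)}(\tau-\omega_{l,k})$ to $w$. It does not lower valuations, and it kills every $x_l^{1/p^k}$ except $x_1^{1/p^j}$. The result is an element $w'$, represented by a sequence $w_i'\in L_i$, such that
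\begin{equation}\label{e:root}
w'=\Pi\,x_1^{1/p^j}(1+\epsilon),\qquad v(\epsilon)\geq\frac\beta{p^j}-\frac\beta{p^{j+1}}-\frac\beta{4p^j}\geq\frac\beta{4p^j}.
\end{equation}

\emph{Case I.} By \eqref{e:root}, $v(w_i')=v(x_{1,i})/p^j$ for almost all $i$. The value group of $L_i$ lies in $p^{-C}\Z_{(p)}$, with $C$ independent of $i$ and $j$. The point $b_i$ is defined over $K_v^{\rm nr}(A[p^n])$, so the valuation of the coefficient $a_{1,i}$ has bounded denominator. Choose a positive multiple $k_1$ of $p^C$, independent of $i$ and $j$, such that $k_1v(a_{1,i})\in\Z$ and $\n:=k_1\n_1/Q\in p^n\Lambda^\vee$. Then
\[
p^j\cdot k_1v(w_i')=k_1v(x_{1,i})\equiv\n\cdot\trop\zeta_i'\pmod\Z,\qquad k_1v(w_i')\in\Z_{(p)}.
\]
Multiplication by $p^j$ is injective on $\Z_{(p)}/\Z$. So $\n\cdot\trop(p^{-j}\zeta_i')\equiv k_1v(x_{1,i})/p^j$ modulo $\Z$. In the limit, $\n\cdot\chi_j\equiv-k_1\beta/p^j$ for every $j$. This contradicts (b).

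\emph{Case II.} For large $J$, \eqref{e:omega} and \eqref{e:root} give
\[
v(\tau w'/w'-1)=v(\omega_{1,j}-1)\leq Cp^{-J-j}.
\]
On the other hand, $G^{u_i-1}$ lies in wild inertia, and by (R7) its image lies in $H(n_i-J-C)$. The subgroup of $G^{u_i-1}$ that fixes $L_i$ therefore has index at most
\[
C\,[H(n_i-J-C):H(n_i+C)]\leq Cp^{J\dim H}=Cp^j .
\]
Lemma~\ref{l:displace} gives $v(\tau_iw_i'/w_i'-1)\geq C^{-1}p^{-j}$. For large $J$ the two estimates are incompatible. This proves Proposition~\ref{p:regular}.\qed

\section{Interpolation Lemmas}

In this section, $y\in Y^\circ(K(T))$ lies above a torsion point $\zeta$ of large order $N$. We put
\[
D=[K(y):K],\qquad\ell=\lceil\log_2(dN^{2g})\rceil,
\]
so that $D\leq2^\ell$. For $R\geq1$ let
\[
\ca M(R)=\{q^{c_0}: q\text{ prime},\ R<q\leq2R,\ q\nmid N\}.
\]
By (R2), for each $m\in\ca M(R)$ we can fix a central element $h_m\in\Gal(K(T)/K)$ that acts on $A[N]$ as multiplication by $m$. The point $h_my$ lies above $m\zeta$. It is defined over $K(y)$, because $h_m$ is central.

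Given a list $\mathbf m=(m_1,\dots,m_s)$ of such integers, put $m_0=1$ and $h_1=1$, and define
\[
Y_{\mathbf m}=\{(z_0,\dots,z_s)\in(Y^\circ)^{s+1}:\pi(z_a)=m_a\pi(z_0)\text{ for all }a\},\qquad P_{\mathbf m}=(h_{m_a}y)_{0\leq a\leq s}.
\]
The affine scheme $Y_{\mathbf m}$ is \'etale over $A$, and it contains $P_{\mathbf m}$. The set $X_{\mathbf m}$ of conjugates of $P_{\mathbf m}$ has exactly $D$ elements. We say that $X_{\mathbf m}$ is \emph{interpolated in degree $k$} if every function on it is the restriction of a polynomial of degree at most $k$ in the coordinates.

\subsection{A lower bound for the interpolation degree}

\begin{lemma}\label{l:det}
Let $Q,e,k\geq1$ and $0<\kappa\leq1$. Suppose that at least $\kappa D$ conjugates $y'$ of $y$ have the following properties: $\ord\omega(\pi y')\geq e$, and $h_{m_a}y'$ is $Q$-regular for $0\leq a\leq s$. If $X_{\mathbf m}$ is interpolated in degree $k$, then
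\[
\kappa\,(\kappa e)^{1/r}\ll_Q m_{\max}\big(k(s+1)+\log D\big),\qquad m_{\max}=\max_am_a .
\]
\end{lemma}

\begin{proof}
Call a point of $X_{\mathbf m}$ \emph{good} if it comes from one of these conjugates. Let $x=(x_0,\dots,x_s)$ be good, and let $\Psi_a$ be the analytic map through $x_a$ given by regularity. Choose $\omega'$ with $(\omega')^Q=\omega(\pi x_0)$.

There are at most $d$ analytic lifts of $z\mapsto\pi(x_a)+\iota(z^Q)$ to $Y^\circ$. By \eqref{e:sigma}, they are permuted by the operation
\[
\Psi(z)\mapsto(\sigma\Psi)\big((\omega')^{-m_a}z\big),
\]
where $\sigma$ acts on the coefficients. The $d!$-th power of this permutation is trivial, and $\sigma$ fixes $\omega'$. So $\sigma^jx_a=\Psi_a((\omega')^{jm_a})$ whenever $d!\mid j$. Consequently the whole orbit of $x$ under $\sigma^{d!}$ consists of values, at roots of unity, of the single analytic map
\[
\Psi_x(z)=(\Psi_a(z^{m_a}))_a,\qquad z\in\ca U(\rho),\quad\rho=1/(m_{\max}Q^2).
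\]
This orbit has at least $e/d!$ elements. So at most $d!\,D/e$ orbits contain good points, and we fix one such map for each of them.

Choose monomials $F_1,\dots,F_D$ of degree at most $k$ such that
\[
\Delta=\det\big(F_a(x)\big)_{a\leq D,\ x\in X_{\mathbf m}}\neq0 .
\]
Points of $Y^\circ$ above torsion points have bounded height, because $\pi^*\ca L$ is ample. So the height of $\Delta$ is $O(D(k(s+1)+\log D))$. Since $\Delta^2\in K^\times$, we get
\begin{equation}\label{e:upper}
v(\Delta)\ll D\big(k(s+1)+\log D\big).
\end{equation}

The coefficient of $z^\n$ in $F_a\circ\Psi_x$ has valuation at least $-kQ+\rho\sum_j|n_j|$. Let $W\geq1$ be an integer, and keep only the terms with $\max_j|n_j|<W$. Then every good column of the matrix is the sum of two vectors. The first has entries of valuation at least $-kQ$, and lies in a fixed space of dimension at most $D_0=d!\,(D/e)(2W)^r$. The second has entries of valuation at least $-kQ+\rho W$.

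Expand $\Delta$ by multilinearity. A nonzero term involves at most $D_0$ vectors of the first kind. By the bound on heights, the columns that are not good lower the valuation by $O(Dk(s+1))$ in total. Hence
\[
v(\Delta)\geq(\kappa D-D_0)\rho W-O_Q\big(Dk(s+1)\big).
\]
Take $W=\lfloor\frac12(\kappa e/(2\cdot d!))^{1/r}\rfloor$, so that $D_0\leq\kappa D/2$, and compare with \eqref{e:upper}. If this $W$ is zero, then $\kappa e$ is bounded and there is nothing to prove.
\end{proof}

\subsection{An upper bound for the interpolation degree}

\begin{lemma}\label{l:curve}
Let $\varepsilon>0$, let $N$ be large in terms of $\varepsilon$, and let $R\geq N^\varepsilon$. Let $Z$ be a smooth projective curve over $\Kb$, and let $f\colon Z\to A$ be nonconstant with $\zeta\in f(Z)$. Put $\delta=\deg f^*\ca L$, and assume that $g(Z)\leq R\delta$. Choose $m_1,\dots,m_{2\ell}$ independently and uniformly from $\ca M(R)$. Then the following holds with probability at least $1-R^{-\ell/4}$: every finite cover $Z'\to Z$ on which all the maps $m_af$ lift to $Y$ has degree greater than $2^\ell$.
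\end{lemma}

\begin{proof}
At most $1/\varepsilon$ primes greater than $R$ divide $N$, so $\#\ca M(R)\gg R/\log R$. For $m\in\ca M(R)$, put $\ca D_m=(mf)^{-1}(\Theta)$. As $m\zeta\notin\Theta$, this set is finite, and
\[
\#\ca D_m\ll m^2\delta\ll R^{2c_0}\delta.
\]
Let $\Sigma$ be the set of $z\in Z$ such that $f(z)$ is torsion of order at most $R^{1/2}$. Then $\#\Sigma\leq\sum_{n\leq R^{1/2}}n^2\delta\leq R^{3/2}\delta$.

We claim that a point $z\notin\Sigma$ lies in $\ca D_m$ for at most $R^{2/3}$ values of $m$. By (R1), there are boundedly many possibilities for $mf(z)\in\Theta$. Each of them determines $m$, unless $f(z)$ has finite order $n$ with $R^{1/2}<n\leq(2R)^{c_0}$. In that case it determines $m=q^{c_0}$ modulo $n$. Only boundedly many primes $q>R$ divide $n$. The others lie in $R^{o(1)}$ classes modulo $n$, since $(\Z/n\Z)^\times$ has $R^{o(1)}$ elements killed by $c_0$. This leaves $R^{1/2+o(1)}$ values of $q$, which proves the claim.

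Say that $m'$ is \emph{close} to $m$ if
\[
\#\big((\ca D_m\cap\ca D_{m'})\smallsetminus\Sigma\big)\geq c_1R^{2c_0}\delta/(2\ell).
\]
By the claim, only $O(\ell R^{2/3})$ elements of $\ca M(R)$ are close to a given $m$.

Suppose now that $Z'\to Z$ has degree at most $2^\ell$, and that all the $m_af$ lift to it. The $a$-th lift generates an intermediate cover $Z_a\to Z$, which is unramified outside $\ca D_{m_a}$. Every proper field extension has degree at least $2$. So there is a set $I$ of $\ell$ indices such that the compositum of the $Z_a$ with $a\in I$ contains all the others.

Let $a'\notin I$. By (R4),
\[
2g(Z_{a'})-2\geq c_1m_{a'}^2\,\delta\,[Z_{a'}:Z].
\]
By the Riemann--Hurwitz formula, $Z_{a'}\to Z$ has at least $c_1m_{a'}^2\delta-2g(Z)$ branch points. At least $c_1R^{2c_0}\delta/2$ of them lie outside $\Sigma$. All of them lie in $\ca D_{m_{a'}}\cap\bigcup_{a\in I}\ca D_{m_a}$. So $m_{a'}$ is close to $m_a$ for some $a\in I$.

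The probability that this happens for some $I$ and all $a'\notin I$ is at most
\[
4^\ell\big(C\ell^2R^{-1/3}\log R\big)^\ell\leq R^{-\ell/4}.\qedhere
\]
\end{proof}

\begin{lemma}\label{l:interp}
There is a constant $C_0\geq2$ with the following property. Let $\varepsilon>0$, let $N$ be large in terms of $\varepsilon$, and put $R_j=N^{\varepsilon C_0^j}$. Form a list $\mathbf m$ from $g$ blocks of length $2\ell$, choosing the entries of the $j$-th block independently and uniformly from $\ca M(R_j)$, for $1\leq j\leq g$. Then, with probability at least $1-1/N$, the set $X_{\mathbf m}$ is interpolated in degree $R_{g+1}$.
\end{lemma}

\begin{proof}
In this proof the constants $C$ do not depend on $\varepsilon$ or $C_0$. For $0\leq j\leq g$, let $Y_j$ and $P_j$ be the scheme and the point attached to the first $j$ blocks. They lie in an affine space of dimension at most $C\ell$.

The coordinates on $Y^\circ$ have poles bounded by a fixed multiple of $\pi^*\Theta$. So the scheme $Y_{(m)}$ attached to a single integer $m$ has degree $\ll(\Theta+[m]^*\Theta)^g\ll m^{2g}$. It is therefore cut out by polynomials of degree $\ll m^{2g}$. Consequently $Y_j$ is cut out by polynomials of degree at most $R_j^C$.

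We construct polynomials $F_1,\dots,F_g$ over $K$, of degree at most $2d\ell$, such that
\[
V_j=Y_j\cap\{F_1=\dots=F_j=0\}
\]
contains $P_j$ and has dimension $g-j$ there. The polynomial $F_j$ will depend only on the first $j$ blocks. For $j=0$ there is nothing to do.

Suppose that $F_1,\dots,F_j$ have been found, with $j<g$. Intersect $V_j$ with $g-j-1$ general hyperplanes through $P_j$, defined over $\Kb$. The intersection $V'$ has dimension one at $P_j$, and it is cut out by polynomials of degree at most $R_j^C$. By B\'ezout's inequality, it has at most $R_j^{C\ell}$ irreducible components.

Let $Z$ be a component of $V'$ through $P_j$. On its smooth projective model, let $f$ be the nonconstant map $\pi(z_0)$, and put $\delta=\deg f^*\ca L$. The bound on poles gives
\[
\deg Z\ll\sum_am_a^2\,\delta\leq R_j^C\delta.
\]
By (R5), the genus of $Z$ is at most $R_j^C\delta$, and this is at most $R_{j+1}\delta$ if $C_0$ is large. So Lemma~\ref{l:curve} applies to $Z$ and the next block. Its conclusion holds for all such $Z$ simultaneously, except with probability at most
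\[
R_j^{C\ell}R_{j+1}^{-\ell/4}\leq R_j^{-\ell}\leq\frac1{gN},
\]
again if $C_0$ is large. Assume that it does hold.

Let $V''$ be the inverse image of $V'$ under the \'etale projection $Y_{j+1}\to Y_j$. Each component $Z'$ of $V''$ through $P_{j+1}$ is a curve that dominates one of the curves $Z$, with degree greater than $2^\ell\geq D$. The function field of $Z'$ is spanned over that of $Z$ by the monomials $\prod_a\varphi(z_a)^{e_a}$, where $a$ runs over the new block and $0\leq e_a<d$. So the polynomials of degree at most $2d\ell$ restrict to a space of dimension greater than $D$ on $Z'$.

Among the polynomials over $K$ of degree at most $2d\ell$, those that vanish at $P_{j+1}$ form a subspace of codimension at most $D$. Hence they do not all vanish on $Z'$. As $K$ is infinite, one of them, $F_{j+1}$, vanishes identically on none of the finitely many curves $Z'$. Then $P_{j+1}$ is isolated in $V''\cap\{F_{j+1}=0\}$. This set is the intersection of $V_{j+1}$ with $g-j-1$ hyperplanes, so $V_{j+1}$ has dimension $g-j-1$ at $P_{j+1}$. This completes the induction.

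With probability at least $1-1/N$, all $g$ steps succeed. Then $P_{\mathbf m}$ is an isolated point of $V_g$. So are its conjugates, since $V_g$ is defined over $K$. By (R5), $X_{\mathbf m}$ is interpolated in degree $C\ell R_g^C\leq R_{g+1}$.
\end{proof}

\section{Proof of Theorem~\ref{t:points}}

Suppose that the theorem is false. By (R1), there are points $y_i\in Y^\circ(K(T))$ above torsion points whose orders tend to infinity. We fix small numbers $\eta,\varepsilon>0$, subject to the constraints \eqref{c:1} and \eqref{c:2} below. The first constraint is
\begin{equation}\label{c:1}
(g+1)\eta\leq c_2/2 .
\end{equation}
By Proposition~\ref{p:regular}, there is $Q$ such that, for infinitely many $i$, a proportion at least $1-\eta^2$ of the conjugates of $y_i$ are $Q$-regular. Let $y$ be such a point, lying above a torsion point of large order $N$. Choose a random list $\mathbf m$ as in Lemma~\ref{l:interp}. Its length is $s=2g\ell\ll\log N$.

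Each $h_m$ permutes the conjugates of $y$. Fix $j\leq g$. By Markov's inequality, all but a proportion $\eta$ of the conjugates $y'$ have the property that $h_my'$ is $Q$-regular for a proportion at least $1-\eta$ of the $m\in\ca M(R_j)$. By Lemma~\ref{l:order} and \eqref{c:1}, a proportion at least $c_2-g\eta-\eta^2\geq c_2/2$ of the conjugates $y'$ have this property for every $j$, are themselves $Q$-regular, and satisfy $\ord\omega(\pi y')\geq N^{c_2}$.

Let $\kappa(\mathbf m)$ be the proportion of conjugates that satisfy the hypotheses of Lemma~\ref{l:det} with $e=N^{c_2}$. The entries of $\mathbf m$ are independent, so the expectation of $\kappa(\mathbf m)$ is at least
\[
\tfrac12c_2(1-\eta)^{2g\ell}\geq2N^{-C_1\eta},
\]
where $C_1$ depends only on $g$ and $N$ is large. The second constraint is
\begin{equation}\label{c:2}
2C_1\eta+(c_0+2)\,\varepsilon\,C_0^{g+1}<c_2/r .
\end{equation}
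In particular $C_1\eta<1$. The conclusion of Lemma~\ref{l:interp} fails with probability at most $1/N$, and $\kappa(\mathbf m)\leq1$. So there is a list $\mathbf m$ such that $\kappa(\mathbf m)\geq N^{-C_1\eta}$ and $X_{\mathbf m}$ is interpolated in degree $R_{g+1}$.

Apply Lemma~\ref{l:det} to this list, with $k=R_{g+1}$ and $m_{\max}\leq(2R_g)^{c_0}$. Since $s$ and $\log D$ are $O(\log N)$, we obtain
\[
N^{c_2/r-2C_1\eta}\ll_QR_{g+1}^{\,c_0+2}=N^{(c_0+2)\varepsilon C_0^{g+1}} .
\]
For large $N$ this contradicts \eqref{c:2}. The constants $c_0$, $c_2$, $C_0$ and $C_1$ do not depend on $\eta$, $\varepsilon$ or $Q$, so both constraints can be met. The theorem follows.\qed

\end{document}
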